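\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tail}{\operatorname{tail}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\psum}{\sideset{}{'}\sum}

\title[Fundamental groups of relatively hyperbolic group factors]{Trivial fundamental group for factors of relatively hyperbolic groups with property (T)}
\author{Claude}
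\date{Autonomous unpublished manuscript}
\keywords{Fundamental group, property (T), relatively hyperbolic group, Schur multiplier}
\subjclass[2020]{46L10, 46L36, 20F67}

\begin{document}

\begin{abstract}
Connes proved that the von Neumann algebra of an icc group with property (T) has countable fundamental group, and Popa conjectured that this fundamental group is trivial. We prove the conjecture for every such group that is hyperbolic relative to a finite family of proper subgroups. No assumption is made on the peripheral subgroups, and the algebra may be twisted by any scalar $2$-cocycle. More generally, a property (T) factor has trivial fundamental group if it embeds irreducibly into an amplification of a relatively hyperbolic group factor without intertwining into a peripheral subalgebra. The main tool is a uniform approximate complete positivity of the radial multipliers $e^{-sd}$ of the coned-off Cayley graph as $s\to0$.
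\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a $\mathrm{II}_1$ factor. For $t>0$, its amplification $M^t$ is the corner $p\,\mathrm M_k(M)\,p$ cut by a projection of unnormalized trace $t$. The fundamental group of Murray and von Neumann is
\[
 \F(M)=\{t>0:M^t\cong M\}.
\]
For a countable group $G$ and a normalized cocycle $\mu\in Z^2(G,\T)$, the twisted group von Neumann algebra $L_\mu(G)$ is generated by unitaries $u_g$ satisfying
\[
 u_gu_h=\mu(g,h)u_{gh},\qquad \tau(u_g)=\delta_{g,1}.
\]
It is a $\mathrm{II}_1$ factor when $G$ is icc, that is, infinite with all nontrivial conjugacy classes infinite. We write $L(G)$ when $\mu=1$.

Connes showed that $\F(L(G))$ is countable if $G$ is icc and has property (T) \cite{Co80}, and posed the problem of computing it \cite[Chapter~V, Appendix~B]{Co94}. Popa found the first factors with trivial fundamental group \cite{Po06a}, and conjectured that $\F(L(G))=\{1\}$ for every icc group with property (T) \cite{Po07}. This was verified for two families of semidirect products by Chifan, Das, Houdayer and Khan \cite{CDHK}, and for a class of wreath-like products by Chifan, Ioana, Osin and Sun \cite{CIOS}. A recent preprint \cite{OAI} treats the icc groups commensurable with property (T) lattices over local fields of characteristic zero, with arbitrary twists.

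Several neighbouring statements are false. Suzuki constructed property (T) groups with twisted group factors whose fundamental groups are nontrivial \cite{Su}. Chifan, Drimbe and Ioana found icc property (T) groups whose factors embed in all their corners \cite{CDI}. Moreover, $L(G)$ need not determine an icc property (T) group $G$; see \cite{Zh}. We prove the conjecture for all relatively hyperbolic groups, by an argument that does not reconstruct the group from its algebra.

\begin{thm}\label{thm:main}
Let $G$ be an icc group with property \textup{(T)} that is hyperbolic relative to a finite family of proper subgroups. Then
\[
 \F(L_\mu(G))=\{1\}\qquad\text{for every }\mu\in Z^2(G,\T).
\]
In particular, $\F(L(G))=\{1\}$.
\end{thm}

The peripheral subgroups are arbitrary. Thus $G$ need not be exact or have the rapid decay property, and every countable group embeds in a group covered by the theorem (Example~\ref{exa:universal}). The conjecture for general property (T) groups is not settled here.

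We deduce Theorem~\ref{thm:main} from a result in which $G$ need not have property (T). An embedding $\pi:N\to M^t$ is a unital normal $*$-homomorphism. It is \emph{irreducible} if its image has trivial relative commutant. Throughout, $\prec$ denotes intertwining in the sense of Popa \cite[Theorem~2.1]{Po06b}.

\begin{thm}\label{thm:general}
Let $G$ be a finitely generated icc group, hyperbolic relative to a finite family $(P_i)$ of subgroups, and let $\mu\in Z^2(G,\T)$. Let $N$ be a $\mathrm{II}_1$ factor with property \textup{(T)}. Suppose that there is an irreducible embedding $\pi:N\to L_\mu(G)^t$ with $\pi(N)\nprec L_\mu(P_i)$ for all $i$. Then $\F(N)=\{1\}$.
\end{thm}

If $\F(N)$ is nontrivial, then $N$ embeds into corners of arbitrarily small trace $t$. We compare $t$ with the relative word length $L$ needed to approximate a Kazhdan set of $N$.

For a free group, the multipliers $e^{-sd}$ are completely positive \cite{Ha79}. In our setting this can fail. We show that it nevertheless holds up to a trace error that tends to zero with $s$, uniformly over the unit ball. Property (T) then bounds the lengths of all elements of $N$ in terms of those of a Kazhdan set. This is an analogue of Paulin's rescaling argument \cite{Pa}. It implies that $L$ grows so slowly that $L^3t\to0$.

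In that range, a rapid decay estimate shows that geodesic triangles without a peripheral centre contribute nothing to products. A quasi-cocycle therefore gives a continuous path of approximate embeddings of $N$. Property (T) makes the endpoints of the path approximately conjugate, and this forces $N$ into a peripheral subalgebra. The estimate is of the kind used by Dru\c tu and Sapir \cite{DS}, and the quasi-cocycle is close to those of Hull and Osin \cite{HO}. Deformations obtained by exponentiating quasi-cocycles were used by Chifan and Sinclair \cite{CS}.

Section~\ref{sec:prelim} fixes the notation and the geometric input. Section~\ref{sec:positivity} establishes approximate positivity. Sections~\ref{sec:growth} and~\ref{sec:deformation} control the lengths and prove the two theorems. Section~\ref{sec:applications} gives consequences and examples, and Appendix~\ref{app} contains the multiplier estimates.

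\section{Preliminaries}\label{sec:prelim}

We fix $G$, $(P_i)$, $\mu$ and $N$ as in Theorem~\ref{thm:general}, and put $M=L_\mu(G)$. The letter $C$ denotes constants depending only on these data and on the choices made in this section. Any further dependence is shown by a subscript.

\subsection{The coned-off graph}

Let $d_S$ be the word metric of a finite generating set $S\not\ni1$. A \emph{cell} is a coset $gP_i$ or a pair $\{g,gs\}$ with $s\in S$. Let $X$ be the bipartite graph that joins each element of $G$ to the cells containing it. Write $V$ for its vertex set and $d$ for its metric, and put $|g|=d(1,g)$. Each element of $G$ lies in boundedly many cells. On $G$, the metric $d$ is even and satisfies $d\le2d_S$. The Gromov products
\[
 (x|y)_o=\tfrac12\bigl(d(o,x)+d(o,y)-d(x,y)\bigr),\qquad o,x,y\in G,
\]
are therefore integers. Every geodesic $[x,y]$ stays at distance at least $(x|y)_o$ from $o$.

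The graph $X$ is hyperbolic and fine \cite{Bo,Hr}. We use two standard facts, valid for suitable integers $\nu,R\ge1$.
\begin{enumerate}
\item[(G1)] In a geodesic triangle with corners in $G$, each element of $G$ on one side is within $d_S$-distance $\nu$ of an element of $G$ on one of the other two sides \cite[Theorem~3.26]{Os06}.
\item[(G2)] Let $x,y\in G$, and let $a,b$ be elements of a cell $\gamma$ that are $d$-nearest to $x$ and to $y$, respectively. If $d_S(a,b)>R$, then every geodesic from $x$ to $y$ passes through $\gamma$.
\end{enumerate}
Fact (G2) is the large-angle property \cite[Section~1]{Da}. If a geodesic avoids $\gamma$ and $a\ne b$, then $a,\gamma,b$ lie on a circuit of bounded length, and fineness bounds $d_S(a,b)$.

Let $I_0(x,y)$ be the set of elements of $G$ lying on some geodesic from $x$ to $y$. Let $I_j(x,y)$ be its closed $j\nu$-neighbourhood for $d_S$. By (G1) for bigons,
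\begin{equation}\label{eq:count}
 \#\{z\in I_j(x,y):d(x,z)=r\}\le C_j\qquad(r\ge0).
\end{equation}
Fix an even integer $c>10\nu$ such that
\begin{equation}\label{eq:four}
 (x|y)_o\ge\min\{(x|z)_o,(y|z)_o\}-c\qquad(o,x,y,z\in G).
\end{equation}
For $j\le2$ and any geodesic $[y,y']$, fact (G1) gives
\begin{equation}\label{eq:move}
 z\in I_j(x,y),\quad d(z,[y,y'])\ge c\quad\Longrightarrow\quad z\in I_{j+1}(x,y').
\end{equation}

\subsection{Kernels and Schur multipliers}

Put $M_\infty=\bigcup_k\mathrm M_k(M)$, with the unnormalized trace $\Tr$ and its norm $\|\cdot\|_2$. An element $x=\sum_g\hat x(g)u_g$ has \emph{length at most $\ell$} if $\hat x(g)=0$ for $|g|>\ell$. The kernel
\[
 x(a,b)=(\mathrm{id}\otimes\tau)(u_axu_b^*),\qquad a,b\in G,
\]
represents $\mathrm M_k(M)$ faithfully and normally on $\ell^2(G)\otimes\C^k$. We suppress matrix indices. Thus each argument of a kernel carries an index, which is summed along with it and does not affect distances.

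A product of kernels around a closed cycle is unchanged when all its arguments are translated by one element of $G$. We write $\sum'$ for a sum modulo this translation, computed by fixing the group coordinate of any one variable. For example, $\|x\|_2^2=\sum'_{a,b}|x(a,b)|^2$.

The \emph{Schur norm} of a scalar kernel is the norm of entrywise multiplication by it on bounded operators. It is submultiplicative, and does not increase under a substitution in either variable. Every kernel $\ind{f(x)=f'(y)}$ has Schur norm at most one. For hyperbolic graphs of bounded degree, part (i) of the next lemma is due to Ozawa \cite{Oz}.

\begin{lem}\label{lem:schur}
Let $o\in G$ and $r\in\Z$.
\begin{enumerate}
\item[(i)] The kernel $(x,y)\mapsto\ind{(x|y)_o\ge r}$ has Schur norm at most $C$.
\item[(ii)] Let $f_i,f_j':G\to G$ be maps, for $1\le i,j\le B$. Suppose that $|a(x,y)|\le1$, and that $a(x,y)$ is determined by $x$, by a label of $y$ taking at most $B$ values, and by the truth values of the inequalities $(f_i(x)|f'_j(y))_o\ge r+l$ with $|l|\le B$. Then $a$ has Schur norm at most $C_B$.
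\end{enumerate}
\end{lem}

See Appendix~\ref{app:schur} for the proof.

For $\operatorname{Re}s>0$ and a base point $o$, put
\[
 c_s=1-e^{-2s},\qquad m_r(h)=e^{-s(d(o,h)-r)}\ind{d(o,h)\ge r}.
\]
Summing a geometric series gives
\begin{equation}\label{eq:expansion}
 e^{-sd(h,k)}=c_s\sum_{r\in\Z}m_r(h)m_r(k)\ind{(h|k)_o\ge r}.
\end{equation}
Hence $e^{-sd}$ has Schur norm at most $C|s|/\operatorname{Re}s$ when $\operatorname{Re}s\le1$. We write $\varphi_s$ for the corresponding map $u_g\mapsto e^{-s|g|}u_g$ on $M_\infty$.

Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Fourier inversion of $e^x\chi(x)$ shows that $\chi(d/\ell)$ has Schur norm at most $C$ for all $\ell\ge1$. The corresponding maps $\chi_\ell$ on $M_\infty$ are therefore uniformly bounded, and their values have length at most $2\ell$.

\subsection{Property (T) and embeddings}

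By \cite[Proposition~1]{CJ}, there is a finite set $F\ni1$ of unitaries of $N$ such that every vector $\xi$ in a Hilbert $N$-bimodule satisfies
\begin{equation}\label{eq:T}
 \operatorname{dist}(\xi,\{N\text{-central vectors}\})\le C\max_{u\in F}\|u\xi-\xi u\|.
\end{equation}

The \emph{size} of an embedding $\pi:N\to pM_\infty p$ is $t(\pi)=\Tr(p)$. Its \emph{conjugates} are the embeddings $v^*\pi(\cdot)v$ with $v\in M_\infty$ and $vv^*=p$. We call $\pi$ \emph{admissible} if it satisfies the hypotheses of Theorem~\ref{thm:general}. Conjugates of an admissible embedding $\pi$ are admissible. So is $\pi\circ\sigma$, for any isomorphism $\sigma$ of $N$ onto a corner $eNe$.

\begin{lem}\label{lem:nocentral}
Let $\pi$ be admissible. Let $\mathcal B$ be a $G$-set in which every stabilizer preserves a finite nonempty subset of $V$. Then the $M$-bimodule $\ell^2(\mathcal B)\otimes L^2(M)$, with diagonal left action, has no nonzero $\pi(N)$-central vector after amplification by $p$.
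\end{lem}

\begin{proof}
This bimodule is a sum of bimodules $L^2\langle M,e_{L_\mu(K)}\rangle$, where $K$ runs over stabilizers. A nonzero central vector gives $\pi(N)\prec L_\mu(K)$ for some $K$. The same then holds for a finite-index subgroup of $K$ that fixes a vertex. That subgroup is finite or conjugate into some $P_i$. Both cases are impossible.
\end{proof}

\section{Approximate positivity of the radial multipliers}\label{sec:positivity}

Our aim is the following estimate. Its point is that $s_0$ does not depend on the elements or on $t$.

\begin{prp}\label{prp:positive}
For every $\eta>0$ there is $s_0>0$ with the following property. If $0<s\le s_0$, and $x_1,\dots,x_n,y_1,\dots,y_n\in M_\infty$ are contractions with $\|x_i\|_2^2,\|y_i\|_2^2\le t$, then
\[
 \sum_{i,j}\Tr\bigl(y_i^*\varphi_s(x_i^*x_j)y_j\bigr)\ge-\eta n^2t.
\]
\end{prp}

We take $s\le1$. By Kaplansky's density theorem, we may assume that all the elements have finite Fourier support. Put
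\[
 v(h)=v_{o,o'}(h)=\sum_ix_i(o,h)y_i(h,o').
\]
For a bounded $G$-invariant family of functions $a_r(o,o',h,k)$, define
\[
 Q[a]=c_s\psum_{o,o',h,k}\ \sum_{r\in\Z}m_r(h)m_r(k)\,a_r(o,o',h,k)\,\overline{v(h)}v(k).
\]
We abbreviate
\[
 f=(h|k)_o,\qquad p_h=(h|o')_o,\qquad p_k=(k|o')_o.
\]
By \eqref{eq:expansion}, the sum in the proposition is $Q[\ind{f\ge r}]$. We will approximate this indicator by two positive kernels. One records the geodesics from $o$ to $h$ and $k$. The other records the places $p_h,p_k$ at which they leave $[o,o']$.

The first kernel comes from averaging over geodesics, as in the usual proofs of property A for hyperbolic graphs. Fix an even integer $D\ge10c$. Let $1\le r\le d(o,h)$, and let $z\in G$ satisfy $d(o,z)\in\{r-1,r\}$. Put
\[
 J_z(h)=\max\{d(z,y):y\in I_1(o,h),\ z\in I_0(o,y),\ d(z,y)\le2D\},
\]
where $\max\varnothing=0$. Set $\zeta_z(h)=1$ if $z\in I_0(o,h)$, and $\zeta_z(h)=(J_z(h)-D)_+/D$ otherwise. Let $\xi_r(h)\in\ell^2(G)$ be the normalization of the vector $(\zeta_z(h))_z$. For $r\le0$ put $\xi_r(h)=\delta_o$. Values $r>d(o,h)$ do not occur in $Q$.

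\begin{lem}\label{lem:vectors}
The unit vector $\xi_r(h)$ is supported in $I_1(o,h)$. If $f<r-c$, then $\langle\xi_r(h),\xi_r(k)\rangle=0$. If $f\ge r+3D$, then $\xi_r(h)$ is supported in $I_2(o,k)$ and $\|\xi_r(h)-\xi_r(k)\|_\infty\le C/D$.
\end{lem}

See Appendix~\ref{app:vectors} for the proof.

We pass from one kernel to the other by a slow cutoff. For $K\ge4D$, put $\vartheta=1-1/K$ and
\[
 \beta_b=(1-\vartheta)\vartheta^{b-4D-1}\ind{b>4D},\qquad
 w(j)=\sum_{b>j}\beta_b\qquad(b,j\in\Z).
\]
Thus $w(j)=1$ for $j\le4D$, and $\sum_b|\beta_b-\beta_{b-1}|=2/K$. Write $w_h=w(p_h-r)$ and $\kappa_r=\langle\xi_r(h),\xi_r(k)\rangle$. Then
\begin{equation}\label{eq:decomposition}
 \ind{f\ge r}=\kappa_rw_hw_k+\ind{p_h,p_k\ge r}(1-w_hw_k)+E^1_r+E^2_r+E^3_r,
\end{equation}
where
\begin{align*}
 E^1_r&=(1-\kappa_r)\ind{f\ge r+3D}\,w_hw_k,\\
 E^2_r&=\bigl(\ind{f\ge r}-\kappa_r\bigr)\ind{f<r+3D}\,w_hw_k,\\
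 E^3_r&=\bigl(\ind{f\ge r}-\ind{p_h,p_k\ge r}\bigr)(1-w_hw_k).
\end{align*}

\begin{lem}\label{lem:errors}
We have $|Q[E^1]|\le Cn^2t/D^2$ and $|Q[E^3]|\le Cn^2t/K$. Moreover, for every $K_0\ge4D$ and every integer $J\ge1$, there is $K\in\{2K_0,4K_0,\dots,2^JK_0\}$ such that
\[
 |Q[E^2]|\le C_Dn^2t\bigl(K_0^{-1}+J^{-1/2}+(2^JK_0s)^{1/2}\bigr).
\]
\end{lem}

See Appendix~\ref{app:errors} for the proof. The choice of $K$ depends on the elements and on $s$.

\begin{proof}[Proof of Proposition~\ref{prp:positive}]
The first term of \eqref{eq:decomposition} is a positive kernel in $(h,k)$, so its contribution is nonnegative. The second contributes $c_s\sum'_{o,o'}\sum_r(|X_r|^2-|Y_r|^2)$, where
\[
 X_r=\sum_hm_r(h)\ind{p_h\ge r}v(h),\qquad
 Y_r=\sum_hm_r(h)\ind{p_h\ge r}w_hv(h).
\]
Fix $o$, and apply Lemma~\ref{lem:schur}(i) in the variables $(h,o')$. Since $c_s\sum_rm_r(h)^2=1$, we get
\[
 c_s\psum_{o,o'}\sum_r|X_r|^2\le Cn^2t.
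\]
Next, $Y_r=X_r-\sum_b\beta_be^{-sb}X_{r+b}$. This convolution operator has symbol
\[
 \frac{\vartheta(1-z)+(1-\vartheta)(1-z^{4D+1})}{1-\vartheta z},\qquad |z|=e^{-s}.
\]
On the unit disc, $(1+\vartheta)|1-z|\le2|1-\vartheta z|$. Hence the symbol has modulus at most $1+CD/K$. The second contribution is therefore at least $-Cn^2tD/K$.

Now apply Lemma~\ref{lem:errors}. Choose $D$ large, then $K_0$ and $J$ large, and finally $s_0$ small.
\end{proof}

\section{The growth of lengths under amplification}\label{sec:growth}

For an embedding $\pi$ and $\ell\ge1$, put
\[
 \tail(\pi,\ell)=\frac1{t(\pi)}\max_{u\in F}\sum_{|g|>\ell}\bigl\|\widehat{\pi(u)}(g)\bigr\|_2^2.
\]
This tends to zero as $\ell\to\infty$. We first show that passing to a corner increases lengths by a factor independent of the trace of the corner. Fix a free ultrafilter $\omega$ on $\mathbb N$.

\begin{lem}\label{lem:corner}
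For every $\ep>0$ there is $\ep_0\in(0,\min\{\ep,1\})$ with the following property. For each $\lambda\in\F(N)\cap(0,1)$ there is $\ell_0$ such that, if $\pi$ is admissible, $\ell\ge\ell_0$ and $\tail(\pi,\ell)\le\ep_0$, then some admissible $\pi'$ satisfies
\[
 t(\pi')=\lambda t(\pi),\qquad \tail(\pi',\ell/\ep_0)\le\ep.
\]
\end{lem}

\begin{proof}
Fix $\ep_0$ and $\lambda$, and suppose that $(\pi_n,\ell_n)$ are counterexamples with $\ell_n\to\infty$. Put $t_n=t(\pi_n)$ and $s_n=\ep_0/\ell_n$. Define $\Phi:N\to N$ by
\[
 \tau(\Phi(x)y)=\lim_\omega t_n^{-1}\Tr\bigl(\varphi_{s_n}(\pi_n(x))\pi_n(y)\bigr).
\]
This map is bounded and induces a positive contraction on $L^2(N)$. In particular it is normal. Since $s_n\to0$, Proposition~\ref{prp:positive} shows that it is completely positive.

Consider the nonnegative quadratic form $\psi(x)=\|x\|_2^2-\tau(\Phi(x)x^*)$. For $u\in F$ we have $\psi(u)\le2\ep_0$. Let $\xi$ be the canonical vector in the bimodule of $\Phi$. Then $\|\xi\|\le1$ and $\langle u\xi u^*,\xi\rangle=1-\psi(u)$ for every unitary $u$. By \eqref{eq:T}, we get $\psi\le C\sqrt{\ep_0}$ on all unitaries. By convexity, the same holds on the unit ball of $N$.

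Let $k=\lfloor1/\lambda\rfloor\ge1/(2\lambda)$. Choose isomorphisms $\sigma_1,\dots,\sigma_k$ of $N$ onto mutually orthogonal corners of trace $\lambda$. For $u\in F$, each sum $\sum_j\pm\sigma_j(u)$ is a contraction. Averaging over the signs gives $\sum_j\psi(\sigma_j(u))\le C\sqrt{\ep_0}$. Hence, for some $j$,
\[
 \max_{u\in F}\psi(\sigma_j(u))\le C\lambda\sqrt{\ep_0},
\]
with $C$ independent of $\lambda$. The embeddings $\pi_n\circ\sigma_j$ have size $\lambda t_n$, and
\[
 \lim_\omega\tail(\pi_n\circ\sigma_j,1/s_n)\le C\sqrt{\ep_0}.
\]
This is a contradiction if $\ep_0$ was chosen with $C\sqrt{\ep_0}<\ep$.
\end{proof}

To iterate this lemma, we must reduce the tail from $\ep$ back to $\ep_0$. We do so in an ultraproduct.

Given numbers $t_n>0$, let $\cM$ consist of the sequences $(x_n)$ in $M_\infty$ for which $\|x_n\|$ and $t_n^{-1/2}\|x_n\|_2$ are bounded, modulo those for which the latter tends to zero along $\omega$. It is a $*$-algebra, contained in the Hilbert ultraproduct for the norms $t_n^{-1/2}\|\cdot\|_2$. Its operator norm balls are closed there, by a diagonal argument. Its corners by projections are ordinary tracial ultraproducts.

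Given also $\ell_n\ge1$, call a vector $(x_n)$ \emph{short} if
\[
 \lim_{K\to\infty}\lim_\omega\ t_n^{-1}\sum_{|g|>K\ell_n}\|\hat x_n(g)\|_2^2=0.
\]
The orthogonal projection $E$ onto the short vectors is the strong limit of $(\chi_{K\ell_n})_n$ as $K\to\infty$. These maps are uniformly bounded in operator norm. Therefore $\cA=E(\cM)$ is a $*$-subalgebra of $\cM$, and $E$ is an $\cA$-bimodule map. For a projection $r\in\cA$, it restricts to the trace-preserving conditional expectation of $r\cM r$ onto the von Neumann subalgebra $r\cA r$.

\begin{lem}\label{lem:commutant}
Let $\pi_n$ be embeddings of size $t_n$, and let $\pi:N\to q\cM q$ be their ultraproduct. Suppose that $\pi(x)=\theta(x)q$, where $\theta:N\to\cA$ is a $*$-homomorphism whose image commutes with $q$. Then $q\in\cA$, and hence $\pi(N)\subseteq\cA$.
\end{lem}

See Appendix~\ref{app:commutant} for the proof.

\begin{lem}\label{lem:shorten}
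There is $\ep_1>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $\pi_n$ are admissible and $\tail(\pi_n,\ell_n)\le\ep_1$, then they have conjugates whose ultraproduct takes values in $\cA$.
\item[(ii)] For every $\ep>0$ there is $K\ge1$ such that every admissible $\pi$ with $\tail(\pi,\ell)\le\ep_1$ has a conjugate $\pi'$ with $\tail(\pi',K\ell)\le\ep$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\pi:N\to p\cM p$ be the ultraproduct, so that $\|p\|_2=1$. The spectral projection $p_0$ of $E(p)$ for $(\frac12,\infty)$ belongs to $\cA$ and satisfies $\|p-p_0\|_2\le2\sqrt{\ep_1}$. Put $\cA_0=p_0\cA p_0$ and $P=p\vee p_0$. Let $e$ be the Jones projection of the inclusion $\cA_0\oplus\C(P-p_0)\subseteq P\cM P$.

For $u\in F$, the element $\pi(u)$ is within $C\sqrt{\ep_1}$ of $\cA_0$. In the basic construction,
\[
 \langle\pi(u)e\pi(u)^*,pep\rangle=\|e(\pi(u))\|_2^2 .
\]
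Applying \eqref{eq:T} to $pep$, we find that this number is at least $1-C\sqrt{\ep_1}$ for every unitary $u\in N$. Also $\|(P-p_0)p\|_2\le2\sqrt{\ep_1}$. For small $\ep_1$, the projection of $\pi(u)$ onto $L^2(\cA_0)$ thus has norm at least $\frac12$.

Popa's criterion \cite[Theorem~2.1 and Corollary~2.3]{Po06b} gives a normal $*$-homomorphism $\theta$ of $N$ into a matrix algebra over $\cA_0$ and a nonzero partial isometry $v=pv$ with $\pi(x)v=v\theta(x)$. Absorbing the matrices into $M_\infty$, we regard $\theta(N)$ as contained in $\cA$ and $v$ as an element of $\cM$.

By \eqref{eq:T} and the irreducibility of each $\pi_n$, we have $\pi(N)'\cap p\cM p=\C p$. Hence $vv^*=p$, and $v$ lifts to partial isometries with $v_nv_n^*=\pi_n(1)$. The conjugates $v_n^*\pi_n(\cdot)v_n$ satisfy the hypothesis of Lemma~\ref{lem:commutant} with $q=v^*v$.

(ii) If this fails, apply (i) to a sequence of counterexamples for $K=1,2,\dots$.
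\end{proof}

\begin{prp}\label{prp:growth}
Suppose that $\F(N)\ne\{1\}$. Then there are admissible embeddings $\pi_n$ of sizes $t_n$, and numbers $L_n\ge1$ with $L_n^3t_n\to0$, such that the following holds. For every $x\in N$ there is a norm-bounded sequence $x_n\in M_\infty$ of elements with finite Fourier support and length at most $L_n$ satisfying
\[
 \lim_\omega t_n^{-1/2}\|x_n-\pi_n(x)\|_2=0.
\]
\end{prp}

\begin{proof}
Take $\ep_1$ from Lemma~\ref{lem:shorten}. Take $\ep_0$ from Lemma~\ref{lem:corner} with $\ep=\ep_1$, and $K$ from Lemma~\ref{lem:shorten}(ii) with $\ep=\ep_0$. Put $A=K/\ep_0$. None of these numbers depends on $\lambda$, so we can choose $\lambda\in\F(N)$ with $\lambda A^3<1$.

Let $\pi_0$ be the embedding given in Theorem~\ref{thm:general}. Choose $\ell\ge\ell_0$ with $\tail(\pi_0,\ell)\le\ep_0$. Applying the two lemmas alternately gives admissible embeddings with
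\[
 t(\pi_n)=\lambda^nt(\pi_0),\qquad\tail(\pi_n,A^n\ell)\le\ep_0.
\]
Replace them by the conjugates of Lemma~\ref{lem:shorten}(i), and put $L_n=2nA^n\ell$ for $n\ge1$. To obtain $x_n$, apply $\chi_{L_n/2}$ to a sufficiently close Kaplansky approximant of $\pi_n(x)$ with finite support.
\end{proof}

\section{The deformation of small corners}\label{sec:deformation}

In this section we show that the conclusion of Proposition~\ref{prp:growth} is impossible. We begin with a quasi-cocycle whose defect is confined to triangles without a peripheral centre.

Say that a cell $\gamma$ \emph{separates} $x,y\in G$ if it has elements $a,b$ as in (G2) with $d_S(a,b)>R$. The cells separating $x$ and $y$ lie on every geodesic between them. List them in order as $\gamma_1,\dots,\gamma_m$, and put $\gamma_0=x$ and $\gamma_{m+1}=y$. In the free abelian group $\Lambda=\Z^{(V\times V)}$, set
\[
 q(x,y)=\sum_{i=0}^m\bigl(\delta_{(\gamma_i,\gamma_{i+1})}-\delta_{(\gamma_{i+1},\gamma_i)}\bigr).
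\]
The map $q$ is equivariant and antisymmetric. For the homomorphism $\partial\delta_{(\gamma,\gamma')}=\delta_{\gamma'}-\delta_\gamma$, we have
\begin{equation}\label{eq:boundary}
 \partial q(x,y)=2(\delta_y-\delta_x).
\end{equation}
Fix $j$ with $j\nu\ge2R+\nu$. Call $(x,y,z)\in G^3$ \emph{centred} if $I_j(x,y)\cap I_j(y,z)\cap I_j(x,z)\ne\varnothing$.

\begin{lem}\label{lem:cocycle}
If $(x,y,z)$ is not centred, then $q(x,y)+q(y,z)=q(x,z)$.
\end{lem}

\begin{proof}
We have $x\neq y$. By (G1), a geodesic $[x,y]$ contains consecutive vertices $a,\gamma,b$ with $a\in I_1(x,z)$ and $b\in I_1(y,z)$. Since $a$ does not witness that the triple is centred, $d_S(a,b)>2R$.

Let $e\in\gamma$ be nearest to $z$. If $d_S(a,e)\le R$, then $\gamma$ separates $y$ and $z$. In that case $e\in I_0(y,z)$, and $a$ would again be a witness. Thus $d_S(a,e)>R$, and likewise $d_S(b,e)>R$. So $\gamma$ separates all three pairs.

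Suppose that $\gamma'$ separates $x$ and $y$ and precedes $\gamma$. Then $\gamma'$ lies on a geodesic from $x$ to $z$, and every geodesic from $\gamma'$ to $y$ or to $z$ passes through $\gamma$. The elements of $\gamma'$ nearest to $y$ are therefore those nearest to $z$. Hence $\gamma'$ separates $x$ and $z$. By symmetry, the two lists starting at any one corner agree as far as $\gamma$, and the identity follows.
\end{proof}

Let $\widetilde M=L^\infty([0,1]^{V\times V})\rtimes_\mu G$ be the twisted crossed product by the generalized Bernoulli action. For $\xi\in\Lambda$ and $\theta\in[0,1]$, let $e_\theta(\xi)$ be the function $z\mapsto\exp(2\pi i\theta\langle\xi,z\rangle)$. On elements with finite Fourier support, define a linear map by
\[
 \alpha_\theta(u_g)=e_\theta(q(1,g))u_g,
\]
and extend it entrywise to matrices. It preserves adjoints and $\|\cdot\|_2$.

\begin{lem}\label{lem:multiplicative}
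If $x,y\in M_\infty$ have finite Fourier support and length at most $L\ge1$, then
\[
 \|\alpha_\theta(x)\alpha_\theta(y)-\alpha_\theta(xy)\|_2\le CL^{3/2}\|x\|_2\|y\|_2.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:cocycle}, the left-hand side is at most twice the supremum of
\[
 \sum_{(1,g,gh)\text{ centred}}\|\hat x(g)\|_2\,\|\hat y(h)\|_2\,\zeta(gh)
\]
over nonnegative unit vectors $\zeta\in\ell^2(G)$ supported where $|g|\le2L$. Translate a witness of each triple to $1$. The sum is then at most
\[
 \sum_{a,b,e}X(a,b)Y(b,e)Z(a,e)\le\|X\|_\HS\|Y\|_\HS\|Z\|_\HS.
\]
Here $X(a,b)=\|\hat x(a^{-1}b)\|_2\ind{1\in I_j(a,b)}$, and $Y,Z$ are defined in the same way from $y,\zeta$. By \eqref{eq:count}, $\|X\|_\HS^2\le CL\|x\|_2^2$, and similarly for $Y$ and $Z$.
\end{proof}

From now on, suppose that $\pi_n$, $t_n$, $L_n$ and the approximants $x_n$ are as in Proposition~\ref{prp:growth}. Put $p_n=\pi_n(1)$. Write $a_n\approx b_n$ if $\lim_\omega t_n^{-1/2}\|a_n-b_n\|_2=0$.

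\begin{prp}\label{prp:conjugate}
There are partial isometries $v_n\in\widetilde M_\infty$ with $v_n^*v_n=p_n$ such that
\[
 \alpha_1(x_n)\approx v_n\pi_n(x)v_n^*\qquad(x\in F).
\]
\end{prp}

\begin{proof}
Define $\widetilde\cM$ from $\widetilde M$ as $\cM$ was defined from $M$. Let $\pi:N\to p\widetilde\cM p$ be the ultraproduct of the $\pi_n$. Fix any sequence $\theta_n\in[0,1]$, and let $\rho(x)$ be the class of $\alpha_{\theta_n}(x_n)$ in the Hilbert ultraproduct. The map $\rho$ is independent of the approximants. It is linear and preserves adjoints and $\|\cdot\|_2$. Since $L_n^3t_n\to0$, Lemma~\ref{lem:multiplicative} gives
\begin{equation}\label{eq:approx}
 \alpha_{\theta_n}(x_n)\alpha_{\theta_n}(y_n)\approx\alpha_{\theta_n}((xy)_n)\qquad(x,y\in N).
\end{equation}

We claim that $\rho$ is a $*$-homomorphism into $\widetilde\cM$. By \eqref{eq:approx} and functional calculus, $\rho(1)$ is represented by projections. Applying \eqref{eq:approx} to $x^*x=1$ then shows that $\rho(x)$ is represented by contractions when $x$ is unitary. So $\rho(N)\subseteq\widetilde\cM$. Replacing the two factors in \eqref{eq:approx} by bounded representatives changes their product by $o(t_n)$ in $\|\cdot\|_1$. Thus $\rho(x)\rho(y)-\rho(xy)$ is orthogonal to $\widetilde\cM$, and the claim follows. Being isometric for $\|\cdot\|_2$, the map $\rho$ is normal, and $\rho(1)$ has the same trace as $p$.

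Consider the continuous functions
\[
 f_n(\theta)=t_n^{-1/2}\inf_{v^*v=p_n}\ \max_{x\in F}\|\alpha_\theta(x_n)-v\pi_n(x)v^*\|_2,\qquad\theta\in[0,1].
\]
We show that there is $\ep>0$ such that, for every sequence $(\theta_n)$,
\begin{equation}\label{eq:gap}
 \lim_\omega f_n(\theta_n)\le\ep\quad\Longrightarrow\quad\lim_\omega f_n(\theta_n)=0.
\end{equation}
Under the hypothesis, nearly optimal partial isometries give $v\in\widetilde\cM$ such that $\rho(1)v$ has norm at least $1-\ep$ and is $2\ep$-central on $F$, for the left action $\rho$ and the right action $\pi$. For small $\ep$, its projection $T$ onto the central vectors is nonzero by \eqref{eq:T}. This projection lies in the closed convex hull of the elements $\rho(u)v\pi(u)^*$, so $T\in\widetilde\cM$.

Now $T^*T$ commutes with $\pi(N)$. The functions $e_1(\xi)$ form an orthonormal basis, so $L^2(\widetilde M)=\ell^2(\Lambda)\otimes L^2(M)$. Lemma~\ref{lem:nocentral} for $\Lambda\setminus\{0\}$ shows that each $\pi_n$ remains irreducible in $p_n\widetilde M_\infty p_n$. By \eqref{eq:T}, $\pi$ is irreducible too. After scaling, therefore, $T^*T=p$. Equality of traces gives $TT^*=\rho(1)$. Hence $\rho=T\pi(\cdot)T^*$, and lifting $T$ proves \eqref{eq:gap}.

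Finally, $\lim_\omega f_n(0)=0$. If $\lim_\omega f_n(1)>\ep$, the intermediate value theorem would give a sequence with $\lim_\omega f_n(\theta_n)=\ep$, contrary to \eqref{eq:gap}. Thus $\lim_\omega f_n(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $\F(N)\ne\{1\}$, and take $\pi_n$ and $v_n$ as above. Let $\mathcal B$ be the $G$-set of nonzero finitely supported functions $V\to\Z$. To the basis vector $e_1(\xi)u_h$ of $L^2(\widetilde M)$, attach the label
\[
 h^{-1}(\partial\xi+2\delta_1)\in\mathcal B.
\]
It is nonzero because its values sum to $2$. By \eqref{eq:boundary}, left multiplication by $\alpha_1(u_g)$ preserves labels. Right multiplication by $u_g$ translates them by $g^{-1}$.

Let $\ell^\infty(\mathcal B)$ act through the labels. This extends the right $M$-action to a normal right action of the semifinite algebra
\[
 \mathcal P=\ell^\infty(\mathcal B)\rtimes_\mu G,
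\]
which commutes with left multiplication by every $\alpha_1(u_g)$. Passing to matrices, define normal states on $p_n\mathcal P_\infty p_n$ by
\[
 \phi_n(T)=t_n^{-1}\langle v_nT,v_n\rangle.
\]
For $x\in F$, Proposition~\ref{prp:conjugate} and \eqref{eq:approx} give
\[
 v_n\pi_n(x)\approx\alpha_1(x_n)v_n,\qquad \alpha_1(x_n)^*\alpha_1(x_n)v_n\approx v_n.
\]
Consequently $\lim_\omega\|\phi_n\circ\operatorname{Ad}\pi_n(x)-\phi_n\|=0$.

By the Powers--St\o rmer inequality, the square roots of the densities of $\phi_n$ are unit vectors that asymptotically commute with $\pi_n(F)$. By \eqref{eq:T}, for some $n$ there is a nonzero $\pi_n(N)$-central vector in $p_nL^2(\mathcal P_\infty)p_n$. Since $L^2(\mathcal P)=\ell^2(\mathcal B)\otimes L^2(M)$, this contradicts Lemma~\ref{lem:nocentral}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ is finitely generated. On any $M$-bimodule, $\xi\mapsto u_g\xi u_g^*$ is a unitary representation of $G$. Hence $M$ has property (T), as in \cite{CJ}.

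Each $P_i$ is proper and almost malnormal, so it has infinite index. Conjugation permutes the natural basis of $\ell^2(G/P_i)\otimes L^2(M)$ up to scalars, with infinite orbits. This bimodule thus has no nonzero central vector, and $M\nprec L_\mu(P_i)$. Apply Theorem~\ref{thm:general} to the identity map of $M$.
\end{proof}

\section{Applications}\label{sec:applications}

Theorem~\ref{thm:general} also applies to factors that are not presented as group algebras. Two $\mathrm{II}_1$ factors are \emph{virtually isomorphic} if there is a nonzero bimodule between them with finite left and right dimensions.

\begin{cor}
Let $G$ and $\mu$ be as in Theorem~\ref{thm:main}. Every $\mathrm{II}_1$ factor $N$ virtually isomorphic to $L_\mu(G)$ has trivial fundamental group. In particular, this holds for all finite-index subfactors and finite-index extensions of $L_\mu(G)$.
\end{cor}

\begin{proof}
An irreducible summand of the bimodule gives an irreducible embedding $\pi:N\to M^t$ of finite index. Property (T) passes to finite-index subfactors. By finiteness of the index, $\pi(N)\prec L_\mu(P_i)$ would imply $M\prec L_\mu(P_i)$. So Theorem~\ref{thm:general} applies.
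\end{proof}

Allowing cocycles also removes the icc assumption.

\begin{cor}
Let $G$ be an infinite group with property \textup{(T)}, hyperbolic relative to a finite family of proper subgroups. Then $L(G)$ is a finite direct sum of $\mathrm{II}_1$ factors with trivial fundamental group.
\end{cor}

\begin{proof}
The group $G$ has a largest finite normal subgroup $K$, and $G/K$ is icc \cite{DGO}. By Clifford--Mackey theory, $L(G)$ is a finite direct sum of matrix algebras over twisted group factors of finite-index subgroups of $G/K$. These subgroups are icc, have property (T), and are hyperbolic relative to proper subgroups.
\end{proof}

\begin{exa}\label{exa:universal}
Every countable group embeds in a group satisfying the hypotheses of Theorem~\ref{thm:main}.
\end{exa}

Indeed, embed it in an infinite finitely generated simple group $P$. Let $H$ be a nontrivial torsion-free hyperbolic group with property (T). Apply Osin's small cancellation theorem \cite[Theorem~2.4]{Os10} to $P*H$, with $H$ as the suitable subgroup. This gives a quotient onto which $H$ surjects, in which $P$ embeds as a proper subgroup, and which is hyperbolic relative to $P$. It has property (T). Dividing by its largest finite normal subgroup produces the required icc group, and $P$ still embeds because it is infinite and simple.

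\appendix
\section{Proofs of the multiplier estimates}\label{app}

We retain the notation of Sections~\ref{sec:prelim}--\ref{sec:growth}.

\subsection{}\label{app:schur}

\begin{proof}[Proof of Lemma~\ref{lem:schur}]
We may take $o=1$ and $r\ge1$. Let $\mathcal G(x)$ be the set of vertices $\gamma\in V$ within distance one of $I_1(1,x)$ such that $r\le d(1,\gamma)\le r+4c$. By \eqref{eq:count}, it has at most $C$ elements. On it, the integer $d(x,\gamma)-|x|+r$ is bounded by $C$. We claim that $(x|y)_1\ge r$ if and only if
\begin{equation}\label{eq:gate}
 d(x,\gamma)+d(\gamma,y)\le|x|+|y|-2r\quad\text{for some }\gamma\in\mathcal G(x)\cap\mathcal G(y).
\end{equation}

Sufficiency is the triangle inequality. If $(x|y)_1\ge r+3c$, take $\gamma\in G$ on $[1,x]$ with $|\gamma|\in\{r+c,r+c+1\}$. Then $\gamma\in I_1(1,y)$ by \eqref{eq:move}. Hence $d(\gamma,y)\le|y|-|\gamma|+4\nu$, and \eqref{eq:gate} holds.

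If $r\le(x|y)_1<r+3c$, then (G1) provides a vertex $\gamma$ on $[x,y]$ within distance one of both $I_1(1,x)$ and $I_1(1,y)$. It satisfies
\[
 (x|y)_1\le d(1,\gamma)\le(x|y)_1+4\nu+2,
\]
so \eqref{eq:gate} holds again.

Enumerate each set $\mathcal G(x)$. Condition \eqref{eq:gate} becomes a Boolean combination of boundedly many conditions of the form $f(x)=f'(y)$. This proves (i).

For (ii), split according to the label and the truth values. This writes $a$ as a sum of at most $C_B$ terms. Each is a product of a bounded function of $x$, a bounded function of $y$, and boundedly many kernels from (i) or their complements.
\end{proof}

\subsection{}\label{app:vectors}

\begin{proof}[Proof of Lemma~\ref{lem:vectors}]
Let $r\ge1$. Suppose that $J_z(h)>D$, and let $y$ attain the maximum. Choose $y'\in I_0(o,h)$ with $d_S(y,y')\le\nu$. By \eqref{eq:move}, $z\in I_1(o,y')\subseteq I_1(o,h)$. This proves the first assertion, and \eqref{eq:count} gives $1\le\|\zeta(h)\|_2\le C$.

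A common point $z$ of the two supports gives $f\ge d(o,z)-4\nu\ge r-c$. This proves the second assertion.

Now let $f\ge r+3D$. The assertion about $I_2(o,k)$ follows from \eqref{eq:move}. For $z\in I_0(o,h)$ we have $J_z(h)=2D$. So $\zeta_z(h)=(J_z(h)-D)_+/D$ for all $z$, and likewise for $k$.

With $y$ as above, $(y|h)_o\ge d(o,y)-2\nu$. By \eqref{eq:four}, $(y|k)_o\ge d(o,y)-2c$. The point of $[z,y]$ at distance $3c$ from $y$ therefore lies in $I_1(o,k)$, by \eqref{eq:move}. Hence $J_z(k)\ge J_z(h)-3c$. By symmetry, $|\zeta_z(h)-\zeta_z(k)|\le3c/D$. Normalizing gives the last assertion.
\end{proof}

\subsection{}\label{app:errors}

\begin{proof}[Proof of Lemma~\ref{lem:errors}]
Expand $\overline{v(h)}v(k)$ into $n^2$ terms. We estimate one of them, writing $x,x',y,y'$ for $x_i,x_j,y_i,y_j$.

\smallskip
\noindent\emph{The term $E^1$.} Fix $o$ and $r\ge1$, and put
\[
 T(h,k)=\ind{f\ge r+3D}\sum_{o'}w_hw_k\,\overline{y(h,o')}y'(k,o').
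\]
The function $1-w_h$ is a convex combination of the indicators $\ind{p_h\ge r+b}$. So Lemma~\ref{lem:schur}(i) gives $\|T\|\le C$. We have
\[
 1-\kappa_r=\tfrac12\sum_z\bigl(\xi_r(h)(z)-\xi_r(k)(z)\bigr)^2.
\]

If a bounded real function $g$ satisfies $|g(h)-g(k)|\le\ep$ on the support of $T$, then $\|[g,T]\|\le\ep\|T\|$. This is Bernstein's inequality for the matrix coefficients of $\theta\mapsto e^{i\theta g}Te^{-i\theta g}$. Apply it twice, using Lemma~\ref{lem:vectors}. The entrywise product of $T$ with the term indexed by $z$ then has norm at most $C/D^2$.

That product is supported on those $h,k$ for which $z\in I_2(o,h)\cap I_2(o,k)$. Each $h$ occurs for at most $C$ values of $z$. Hence $\|(1-\kappa_r)T\|\le C/D^2$, the product being entrywise. Pair this matrix with the vectors $m_r(h)x(o,h)$ and $m_r(k)x'(o,k)$, and sum over $r$ with weight $c_s$. The result is at most $Ct/D^2$.

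\smallskip
\noindent\emph{Arrays along $[h,k]$.} For the other two terms, we fix $(h,k)$ first. Put
\[
 A(o)=\overline{x(o,h)}x'(o,k),\qquad A'(o')=\overline{y(h,o')}y'(k,o'),\qquad \rho(o)=(o|k)_h,
\]
and
\[
 \Delta=\rho(o')-\rho(o)=p_k-p_h,\qquad\sigma=p_h-f.
\]
By \eqref{eq:four},
\begin{equation}\label{eq:sigma}
 |\sigma|\le c\quad\text{whenever }\Delta>c\text{ or }p_k>f+c.
\end{equation}
We substitute $r=f+l$. Then $m_r(h)m_r(k)=e^{-sd(h,k)}e^{2sl}$ whenever this product is nonzero.

For an array $Z_m(h,k)$ indexed by $0\le m\le d(h,k)$, with $G$-invariant modulus, put
\[
 \|Z\|^2=c_s\psum_{h,k}e^{-sd(h,k)}\sum_m|Z_m(h,k)|^2.
\]
Suppose that $Z_m=\sum_oa_m(o;h,k)A(o)$, and that $(o,k)\mapsto a_m(o;h,k)$ has Schur norm at most one for all $h$ and $m$. Then
\begin{equation}\label{eq:array}
 \|Z\|^2\le2t.
\end{equation}
Indeed, $\sum_k|Z_m(h,k)|^2\le\sum_o|x(o,h)|^2$, while $e^{-sd(h,k)}\le e^{-sm}$ and $c_s\sum_{m\ge0}e^{-sm}\le2$. The same bound holds with $A'$ in place of $A$. It also holds with $h$ and $k$ interchanged and $m$ replaced by $d(h,k)-m$.

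We apply this to the functions
\[
 \Omega_l(o;h,k)=e^{2sl}\bigl(\ind{l\le0}-\kappa_{f+l}\bigr),\qquad-3D<l\le c,
\]
taken to be zero unless $f+l\le\min\{d(o,h),d(o,k)\}$. We claim that the kernel $(o,k)\mapsto\Omega_l\ind{\rho(o)=m}$ has Schur norm at most $C_D$.

With $h,m,l$ fixed, the number $r=d(o,h)-m+l$ and the vector $\xi_r(h)$ depend only on $o$. The definition of $\xi_r(k)$ involves only elements of $I_1(o,k)$ whose distance from $o$ is within $4D$ of $f$. By (G1), these lie in $I_2(h,o)\cup I_2(h,k)$, and their distance from $h$ is within $5D$ of $m$.

Form a list consisting of $o$ and the elements $u\in I_3(h,o)$ with $|d(h,u)-m|\le10D$. Form the corresponding list for $k$. Both have at most $C_D$ members. Let the label of $k$ record $\min\{d(h,k)-m,10D\}$, the numbers $d(h,u)-m$ and $d(h,u)+d(u,k)-d(h,k)$ for the elements $u$ of its list, their mutual distances, and which pairs of them are $\nu$-close for $d_S$.

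When $\rho(o)=m$, all Gromov products at $h$ between the two lists lie within $C_D$ of $m$. Together with $o$ and the label, they determine the coincidences between the lists and every condition in the definition of $\xi_r(k)$. They therefore determine $\Omega_l$. The claim follows from Lemma~\ref{lem:schur}(ii).

\smallskip
\noindent\emph{Separation of $o$ and $o'$.} Let $a_m(o)$ be either $\ind{\rho(o)\le m}$ or $\Omega_l\ind{\rho(o)=m}$. We show that, for all integers $b\ge3c$ and $e$,
\begin{equation}\label{eq:separate}
 c_s\psum_{h,k}e^{-sd(h,k)}\sum_m\Bigl|\sum_{o,o'}a_m(o)\ind{\rho(o')\ge m+b,\ \sigma=e}A(o)A'(o')\Bigr|\le C't.
\end{equation}
Here $C'=C$ in the first case and $C'=C_D$ in the second.

Only $0\le m\le d(h,k)-b$ contributes. Choose the geodesics $[h,k]$ equivariantly. Let $z\in G$ be the point of $[h,k]$ at distance $m+c$ or $m+c+1$ from $h$. The \emph{type} of $u\in G$ is the function
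\[
 g\longmapsto d(u,zg)-d(u,z),\qquad d_S(1,g)\le2\nu.
\]
There are at most $C$ types.

For $u\in\{h,o\}$ and $u'\in\{k,o'\}$, two applications of \eqref{eq:move} give $z\in I_2(u,u')$. Thus $d(u,u')-d(u,z)-d(z,u')$ is the minimum of the sum of the two types. Since
\[
 2\sigma=d(o,o')+d(h,k)-d(h,o')-d(o,k),
\]
the number $\sigma$ is determined by the four types. The inner sum in \eqref{eq:separate} is therefore bounded by at most $C$ products $|Z_mZ'_m|$. Here $Z_m$ sums $a_m(o)A(o)$ over one type, and $Z'_m$ sums $\ind{\rho(o')\ge m+b}A'(o')$ over one type.

The type of $o'$ is determined by a label of $k$ and the products $(o'|zg)_h$, which lie within $C$ of $m$. Lemma~\ref{lem:schur} and \eqref{eq:array} give $\|Z'\|^2\le Ct$, uniformly in $b$. The same argument bounds $Z$ in the second case. In the first case it applies with base point $k$. The Cauchy--Schwarz inequality now proves \eqref{eq:separate}.

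\smallskip
\noindent\emph{The term $E^3$.} If $E^3_r\ne0$, then $\max\{p_h,p_k\}>r+4D$ and $\min\{p_h,p_k\}<r+c$. By symmetry, it suffices to treat the part where $\Delta>0$. By \eqref{eq:sigma}, after the factor $e^{-sd(h,k)}$ is removed, this part is a linear combination with bounded coefficients of the functions
\[
 \ind{\sigma=e}\bigl(1-w(\Delta+e-l)\bigr),\qquad|e|,|l|\le c.
\]
Summation by parts gives
\[
 1-w(\Delta+e-l)=\sum_b(\beta_{b+e-l}-\beta_{b+e-l-1})\sum_m\ind{\rho(o)\le m}\ind{\rho(o')\ge m+b}.
\]
The coefficients vanish for $b<3c$, and their absolute values sum to $2/K$. So \eqref{eq:separate} gives the bound $Ct/K$.

\smallskip
\noindent\emph{The term $E^2$.} By Lemma~\ref{lem:vectors}, its contribution is
\[
 \sum_{-3D<l\le c}c_s\psum_{h,k}e^{-sd(h,k)}\sum_{o,o'}\Omega_l\,w_hw_k\,A(o)A'(o').
\]
Since $\min\{p_h,p_k\}\le f+c\le r+4D$, we have $w_hw_k=w_h+w_k-1$. Also $w_k=w(\Delta+\sigma-l)$. By \eqref{eq:sigma},
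\[
 w(\Delta-l)-w_k=\sum_{|e|\le c}\ind{\sigma=e}\sum_b(\beta_{b+e-l}-\beta_{b-l})\ind{\Delta\ge b}.
\]
These coefficients vanish for $b<3c$, and their absolute values sum to at most $C/K$. By \eqref{eq:separate}, replacing $w_k$ by $w(\Delta-l)$ costs at most $C_Dt/K$. Symmetrically, we replace $w_h$ by $w(-\Delta-l)$. This replaces $w_hw_k$ by $w(|\Delta|-l)$.

What remains is at most $\sum_l\|Z^l\|\,\|U^l\|$, where
\[
 Z^l_m=\sum_{\rho(o)=m}\Omega_lA(o),\qquad U^l_m=\sum_{o'}w(|\rho(o')-m|-l)A'(o').
\]
We know that $\|Z^l\|^2\le C_Dt$. Put $H_j=\sum_{\rho(o')\ge j}A'(o')$ for $j\ge1$, and $H_j=0$ for $j\le0$. By \eqref{eq:array}, $\|H\|^2\le Ct$. For $m\ge0$,
\[
 U^l_m=w(m-l)\,(y'y^*)(k,h)+\sum_b\beta_b\bigl(H_{m-b-l+1}-H_{m+b+l}\bigr).
\]
The first summand has squared array norm at most $CsKt$. The second is a convolution applied to $H$. Its symbol $g_K$ on the unit circle satisfies
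\[
 |g_K(z)|\le C\min\bigl\{K|1-z|,\ (K|1-z|)^{-1}\bigr\}.
\]
The first bound holds because $\sum_bb\beta_b=4D+K$. The second holds because $|\sum_b\beta_bz^b|=K^{-1}|1-\vartheta z|^{-1}$.

It follows that $\sum_{j\ge1}|g_{2^jK_0}|^2\le C$. Apply Plancherel's theorem, and sum over $l$ and over the $n^2$ terms. For one of the $J$ allowed values of $K$, the squared norms of the convolutions add up to at most $C_Dn^2t/J$. For this $K$, the Cauchy--Schwarz inequality gives the stated bound.
\end{proof}

\subsection{}\label{app:commutant}

\begin{proof}[Proof of Lemma~\ref{lem:commutant}]
Put $y=q-E(q)$ and $y'=E(q)y$. Both commute with $\theta(N)$ and are annihilated by $E$. Since $q$ lies under the support of $E(q)$, it suffices to prove that $y'=0$.

Using $1-\chi_\ell$ and a diagonal argument, choose bounded representatives $y_n,y'_n$ whose Fourier coefficients vanish for $|g|\le R_n$, where $\lim_\omega R_n/\ell_n=\infty$.

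Fix $\eta>0$. The factor $N$ is not injective, so \cite[Lemma~2.2]{Ha85} gives an average of operators $u\otimes\bar u$ with minimal tensor norm less than one. Taking a power, we obtain unitaries $u_1,\dots,u_m\in N$ with
\begin{equation}\label{eq:noninjective}
 \Bigl\|\frac1m\sum_iu_i\otimes\bar u_i\Bigr\|_{\min}\le\eta^2.
\end{equation}

Let $K\ge c$. Put $W=100K\ell_n$ and $x_i=\chi_{K\ell_n}(\theta(u_i)_n)$, using contractive representatives. All limits below are taken first along $\omega$ and then as $K\to\infty$. Define
\[
 \Sigma_j=\{(a,b):1\in I_j(a,b),\ W\le|a|\le2W\}\qquad(j=0,1),
\]
and consider the kernels
\[
 Y(a,b)=y_n(a,b)\ind{1\in I_2(a,b)}\chi(|a|/3W),\qquad Y'=y'_n\mathbf 1_{\Sigma_0}.
\]
Counting translates with \eqref{eq:count} gives
\begin{equation}\label{eq:HS}
 \|Y\|_\HS^2\le CW\|y_n\|_2^2,\qquad \|Y'\|_\HS^2\ge\tfrac13W\|y'_n\|_2^2,\qquad
 \|z\mathbf 1_{\Sigma_1}\|_\HS^2\le CW\|z\|_2^2
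\end{equation}
for $z\in L^2(M_\infty)$. Because $R_n/W\to\infty$, \eqref{eq:move} shows that $Y'x_i$ is supported in $\Sigma_1$.

We also have
\begin{equation}\label{eq:left}
 \|(zY)\mathbf 1_{\Sigma_1}\|_\HS^2\le CW\|y_n\|^2\|z\|_2^2\qquad(z\in L^2(M_\infty)).
\end{equation}
To see this, translate the row index to $1$. The old origin becomes a point $g(b)\in I_1(1,b)$ with $r=|g(b)|\in[W,2W]$. These points can be enumerated by at most $CW$ partially defined functions $g$, each with a fixed $r$. For each of them we must bound the vector
\[
 b\longmapsto\sum_az(1,a)\,y_n(a,b)\,\ind{g(b)\in I_2(a,b)}\,\chi\bigl(d(a,g(b))/3W\bigr).
\]
The last factor has Schur norm at most $C$. The indicator equals $1$ if $(a|b)_1\le r-2c$, by \eqref{eq:move}, and equals $0$ if $(a|b)_1>r+c$. In between, it is determined by a label of $b$ and by the Gromov products of $a$ with $b$ and with the points within $d_S$-distance $2\nu$ of $g(b)$. These products lie within $C$ of $r$. So Lemma~\ref{lem:schur} bounds its Schur norm by $C$, which proves \eqref{eq:left}.

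Split $\pi_n(u_i)=z_i+z_i'+z_i''$ according to whether $|g|\le2K\ell_n$, $2K\ell_n<|g|\le8W$, or $|g|>8W$. On $\Sigma_1$, the kernel $z_iY$ equals that of $z_iy_n$ by \eqref{eq:move}, and $z_i''Y$ vanishes. The middle part has $\|z_i'\|_2=o(\sqrt{t_n})$, so it is negligible by \eqref{eq:left}.

Moreover, $z_i$ converges in $L^2$ to $E(\pi(u_i))=\theta(u_i)E(q)$. Hence $z_iy_nx_i^*$ converges in $L^2$ to $y'$. Using \eqref{eq:HS}, we obtain
\[
 \langle\pi_n(u_i)Yx_i^*,Y'\rangle=\langle\pi_n(u_i)Y,Y'x_i\rangle=\|Y'\|_\HS^2+o(Wt_n).
\]

On the other hand, Haagerup's inequality \cite[Lemma~2.4]{Ha85} states that
\[
 \Bigl\|\sum_i a_i\otimes\bar b_i\Bigr\|^2\le\Bigl\|\sum_i a_i\otimes\bar a_i\Bigr\|\,\Bigl\|\sum_i b_i\otimes\bar b_i\Bigr\|.
\]
Together with \eqref{eq:noninjective} and $\|x_i\|\le C$, it gives
\[
 \Bigl\|\frac1m\sum_i\pi_n(u_i)Yx_i^*\Bigr\|_\HS\le C\eta\|Y\|_\HS.
\]
Average the preceding identity over $i$, divide by $Wt_n$, and pass to the limit. By \eqref{eq:HS}, we get $\|y'\|_2^2\le C\eta\|y\|_2\|y'\|_2$. Since $\eta$ is arbitrary, $y'=0$.
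\end{proof}

\end{document}
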